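\documentclass{amsart}
\usepackage{amssymb}

\title[Polynomials with full level structure]{Polynomials whose points of a given period are all rational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P35 (Primary) 37P45, 14G05 (Secondary)}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\polym}[1]{\mathsf{P}_{#1}}
\newcommand{\per}[2]{\operatorname{Per}_{#1}({#2})}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\begin{abstract}
For every number field $K$ there is an $N$ such that no polynomial over $K$ of degree at least two has all of its points of period dividing $N$ in $K$. Over $\QQ$ one may take $N=8$. This settles the full-level case of the uniform boundedness problem for polynomials over a fixed number field, with a level independent of the degree. We also prove that the moduli space of polynomials of degree $d$ with full level $n$ structure has finitely many points over each number field when $n\geq 5$, and we obtain a similar result for quadratic rational maps.
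\end{abstract}

\maketitle

\section{Introduction}

Morton and Silverman~\cite{ms1} conjectured that a rational function over a number field $K$ has a number of $K$-rational preperiodic points bounded in terms of its degree and $[K:\QQ]$. Doyle and Silverman~\cite{ds} recast this as a statement about moduli spaces of maps with marked points, much as bounds on torsion are statements about modular varieties. For principally polarized abelian varieties, one case of the torsion problem is easy in every dimension: if \emph{all} of the $n$-torsion is rational, then the Weil pairing puts the $n$th roots of unity in $K$. The corresponding dynamical problem is to find an $n$ such that no polynomial of degree $d$ over $K$ has all of its points of period dividing $n$ rational. No pairing is available here, and to our knowledge the problem has been open for every $d\geq 3$, even over $\QQ$. We solve it, with an $n$ that does not depend on $d$.

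Write $f^n$ for the $n$th iterate of $f$. We say that a polynomial $f\in K[z]$ of degree at least $2$ \emph{splits at level $n$} over $K$ if every root of $f^n(z)-z$ lies in $K$. Conjugacy always means conjugacy over $\overline{K}$. Let $\polym{d}$ be the moduli space of polynomials of degree $d$, which has dimension $d-1$, and let $\per{1}{1}\subseteq\polym{d}$ be the hypersurface of polynomials with a multiple fixed point. Fixed points and critical points of polynomials are understood to be finite.

\begin{Theorem}\label{th:main}
Let $K$ be a number field.
\begin{enumerate}
\item For each composite $n\geq 10$, the polynomials that split at level $n$ over $K$, of all degrees taken together, lie in finitely many conjugacy classes.
\item There is an integer $N=N(K)$ such that no polynomial of any degree $d\geq 2$ splits at level $N$ over $K$.
\end{enumerate}
\end{Theorem}

The level $N$ has to depend on $K$, since any polynomial splits at a given level over some number field. There is also no local obstruction. If $v$ is a finite place with uniformizer $\varpi$, then $(z^2-z)/\varpi$ has two contracting inverse branches on the integers of $K_v$, so all of its periodic points lie in $K_v$. At an archimedean place the same is true of $z^2-2$.

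One consequence of Theorem~\ref{th:main} is a finiteness statement of Shafarevich type, which needs no hypothesis on the reduction of $f$.

\begin{Corollary}\label{cor:shaf}
Fix $d\geq 2$, a composite $n\geq 10$, and a finite set $S$ of places of $K$. The polynomials $f\in K[z]$ of degree $d$ for which the splitting field of $f^n(z)-z$ is unramified outside $S$ lie in finitely many conjugacy classes.
\end{Corollary}

The difficulty in Theorem~\ref{th:main} is that it concerns rational points on varieties of unbounded dimension. We get around this by following a single number, the multiplier $\lambda$ of a fixed point. At most places we learn nothing about $\lambda$. Suppose, however, that $\lambda$ is congruent at a place $v\nmid n$ to a root of unity $\zeta\neq 1$ of order $q$ dividing $n$. Then $f$ acts near the fixed point almost as a rotation of order $q$, and $v(\lambda-\zeta)$ is a sum of equal contributions from the $q$ points of each nearby cycle. If $f$ splits at level $n$, it follows that
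\[v(\lambda-\zeta)\equiv 0\pmod q.\]
What matters is that this holds however bad the reduction of $f$ is at $v$, and whatever its degree. The congruences lift $\lambda$ to a point, over a fixed number field, on a curve that depends only on $n$. Faltings' theorem then confines $\lambda$ to a finite set, and a count of critical points bounds the degree and recovers $f$ up to finitely many choices.

In a fixed degree, the method reaches prime levels and smaller ones.

\begin{Theorem}\label{th:fixed}
Let $K$ be a number field, let $d\geq 2$, and let $n\geq 4$. The polynomials of degree $d$ that split at level $n$ over $K$ are not Zariski dense in $\polym{d}$. If $n\geq 5$, only finitely many of their conjugacy classes lie outside $\per{1}{1}$.
\end{Theorem}

Thus for $n\geq 5$ the $(d-1)$-dimensional moduli space of polynomials $f$ with $d^n$ distinct marked fixed points of $f^n$ has finitely many points over every number field. Non-density fails for $n\leq 2$, since $z^2+(1-s^2)/4$ splits at level $2$ whenever $s=t+t^{-1}$ with $t\in K^\times$. Our method does not decide the case $n=3$.

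The use of Faltings' theorem makes $N(K)$ ineffective in general. Over $\QQ$, it can be replaced by two descents of Fermat.

\begin{Theorem}\label{th:Q}
If $f\in\QQ[z]$ has degree at least $2$, then $f^8(z)-z$ has an irrational root.
\end{Theorem}

A rational function $f\in K(z)$ is said to split at level $n$ if every fixed point of $f^n$ is in $\PP^1(K)$. Our local argument does not apply to all rational functions, because these can degenerate to rotations of finite order. In degree two this can be circumvented.

\begin{Theorem}\label{th:quad}
Let $K$ be a number field. For each even $n\geq 10$, the quadratic rational functions that split at level $n$ over $K$ lie in finitely many conjugacy classes. There is a level at which no quadratic rational function splits over $K$.
\end{Theorem}

The closest earlier results concern one-parameter families, where the moduli spaces are curves. For $z^2+c$ over $\QQ$, Morton~\cite{morton} and Flynn, Poonen, and Schaefer~\cite{fps} ruled out rational points of exact period $4$ and $5$. Krumm~\cite{krumm} showed that the Galois group of the points of period $5$, $6$, $7$, or $9$ is the generic one for all but finitely many $c\in\QQ$. Growth of the genus and gonality of the relevant curves was proved by Doyle and Poonen~\cite{dp} for $z^d+c$, and by Ji and Xie~\cite{jx} for much more general one-parameter families. Ingram~\cite{ingram} proved uniform boundedness for certain base changes of weighted homogeneous families, and R.~Zhang~\cite{zhang} recently proved it over each number field for the periodic points of $z^d+c$ with $d\geq 4$. For the whole family of polynomials of degree $d$, Benedetto's bound~\cite{benedetto} grows with the number of bad places, and Looper's uniform bound~\cite{looper} assumes a generalization of the $abc$ conjecture. For quadratic rational functions, Blanc, Canci, and Elkies~\cite{bce} showed that marking a point of period $6$ gives a surface of general type, so that non-density of its rational points would follow from the Bombieri--Lang conjecture.

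The theorems above are unconditional, and apply to the entire moduli space with no restriction on bad places. They do not bound the period of an individual rational point, and so the full conjecture of Morton and Silverman remains open.

Section~\ref{sec:local} contains the local congruence. Section~\ref{sec:global} turns it into a finiteness statement for multipliers, and deduces Theorem~\ref{th:main}. Theorems~\ref{th:fixed} and~\ref{th:Q} are proved in Section~\ref{sec:small}, and Theorem~\ref{th:quad} in Section~\ref{sec:quad}.

\section{Local congruences}\label{sec:local}

Throughout this section $\Omega$ is an algebraically closed field of characteristic $0$, complete with respect to a non-trivial real valuation $v$. We write $\OO$ for its valuation ring, $\mm$ for the maximal ideal, $\kappa$ for the residue field, and a bar for reduction modulo $\mm$.

If $\Psi\in\OO[z]$ and $\overline{\Psi}\neq 0$, then Gauss' lemma gives
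\begin{equation}\label{eq:gauss}
\Psi(z)=u\prod_{v(x)\geq 0}(z-x)\prod_{v(x)<0}(1-z/x),\qquad u\in\OO^\times,
\end{equation}
where $x$ runs over the roots of $\Psi$ with multiplicity. In particular, the roots of $\Psi$ in $\OO$ reduce to the roots of $\overline{\Psi}$, with multiplicity.

A \emph{disc} is a set $D=a+\rho\OO$ with $\rho\in\Omega^\times$. If $f\in\Omega[z]$ is non-constant, we can write $f(a+\rho z)=f(a)+\rho' g(z)$ with $g\in\OO[z]$ and $\overline{g}$ non-constant. By~\eqref{eq:gauss}, $f(D)$ is the disc $f(a)+\rho'\OO$. The integer $\deg_D f=\deg\overline{g}$ does not depend on the choices, and is multiplicative under composition. Applying~\eqref{eq:gauss} to $g'$ shows that
\begin{equation}\label{eq:crit}
\text{$f$ has $\deg_Df-1$ critical points in $D$, if $\deg_D f\neq 0$ in $\kappa$,}
\end{equation}
again with multiplicity.

Let $F\in\Omega[z]$ have degree at least $2$, and for $D=a+\rho\OO$ set
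\[F_D(z)=\rho^{-1}\left(F(a+\rho z)-a\right).\]
We call $D$ \emph{essential} for $F$ if $F(D)=D$ and $\deg_DF\geq 2$. Equivalently, $F_D\in\OO[z]$ and $\deg\overline{F}_D\geq 2$. The following properties are standard.

\begin{Lemma}\label{lem:discs}
Let $F\in\Omega[z]$ have degree at least $2$.
\begin{enumerate}
\item\label{it:count} If $D$ is essential and $j\geq 1$, then $D$ contains $(\deg_DF)^j$ fixed points of $F^j$, with multiplicity. In the coordinate $(z-a)/\rho$ they reduce to the roots of $\overline{F}_D^{\,j}(z)-z$, and their multipliers reduce to the multipliers of those roots.
\item\label{it:exists} Each fixed point of $F$ with multiplier in $\OO$ lies in an essential disc, and distinct essential discs are disjoint.
\item\label{it:few} If the fixed points in~\textup{(\ref{it:count})} lie in a subfield $L\subseteq\Omega$ with residue field $\FF_p$, then $\overline{F}_D^{\,j}(z)-z$ has at most $p$ distinct roots.
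\item\label{it:permute} If $F=f^k$, then $f$ permutes the essential discs of $F$ in cycles of length dividing $k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For~(\ref{it:count}), apply~\eqref{eq:gauss} to $F_D^j(z)-z$.

For~(\ref{it:exists}), let $w$ be a fixed point with multiplier $\lambda\in\OO$, and write $F(w+z)=w+\lambda z+\sum_{i\geq 2}a_iz^i$. Every disc containing $w$ has the form $w+\rho\OO$. It is essential exactly when $\min_{i\geq 2}v(a_i\rho^{i-1})=0$, that is, when
\[v(\rho)=\max_{i\geq 2}\frac{-v(a_i)}{i-1}.\]
The value group is divisible, so $w$ lies in exactly one essential disc. If two essential discs meet, then one contains the other. The smaller contains such a point $w$ by~(\ref{it:count}), so they are equal.

For~(\ref{it:few}), we may assume that two points $x_0,x_1\in L\cap D$ have different reductions. Then we may take $a=x_0$ and $\rho=x_1-x_0$, after which every point of $L\cap D$ reduces into $\FF_p$.

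For~(\ref{it:permute}), if $D$ is essential then $F(f(D))=f(D)$, and $\deg_{f(D)}F$ and $\deg_DF$ are both equal to $\prod_{j=0}^{k-1}\deg_{f^j(D)}f$.
\end{proof}

We state the congruence for rational functions, with Section~\ref{sec:quad} in mind. Let $R\subseteq\OO[[z]]$ be the ring of quotients $A/B$ with $A,B\in\OO[z]$ and $B(0)\in\OO^\times$. Each $g\in R$ has a reduction $\overline{g}\in\kappa(z)$, and $g(x)\equiv g(0)\pmod{\mm}$ for $x\in\mm$. The elements of $R$ that vanish at $0$ are closed under composition, and composition commutes with reduction. The computation below, relating a multiplier to the distances to nearby cycles, is of a kind used by Morton and Silverman~\cite{ms2} and by Lindahl and Rivera-Letelier~\cite{lrl}.

\begin{Lemma}\label{lem:congruence}
Let $q\geq 2$ be non-zero in $\kappa$, and let $\zeta$ be a primitive $q$th root of unity. Let $g\in R$ satisfy $g(0)=0$ and $\deg\overline{g}\geq 2$, and suppose that $\lambda=g'(0)$ satisfies $0<v(\lambda-\zeta)<\infty$. If every non-zero $x\in\mm$ with $g^q(x)=x$ has $v(x)\in\ZZ$, then
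\[v(\lambda-\zeta)\in q\ZZ.\]
\end{Lemma}

\begin{proof}
Write $g^q(z)-z=z\Psi(z)/B(z)$ with $\Psi,B\in\OO[z]$ and $B(0)\in\OO^\times$. Since $\deg\overline{g}\geq 2$, the iterate $\overline{g}^{\,q}$ is not the identity, and so $\overline{\Psi}\neq 0$. The $q$th roots of unity are distinct modulo $\mm$, and so~\eqref{eq:gauss} gives
\begin{equation}\label{eq:sum}
v(\lambda-\zeta)=v(\lambda^q-1)=v(\Psi(0))=\sum_{x}v(x).
\end{equation}
Here $x$ runs over the non-zero fixed points of $g^q$ in $\mm$, with multiplicity.

For non-zero $x\in\mm$, both $g(x)/x$ and $g'(x)$ are congruent to $\zeta$ modulo $\mm$. The first congruence shows that $v(g(x))=v(x)$ and that $g^j(x)/x\equiv\zeta^j$. Hence $g$ permutes the points in~\eqref{eq:sum} in cycles of length exactly $q$, and $v$ is constant on each cycle. The second shows that $g$ is invertible as a formal power series at $x$. It therefore conjugates the germ of $g^q$ at $x$ to the germ at $g(x)$, and so the multiplicity is also constant on each cycle. Each cycle thus contributes an element of $q\ZZ$ to~\eqref{eq:sum}.
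\end{proof}

For a polynomial, a suitable coordinate always exists, and it can be chosen rationally.

\begin{Lemma}\label{lem:polycong}
Let $q$ and $\zeta$ be as in Lemma~\ref{lem:congruence}. Let $F\in\Omega[z]$ have degree at least $2$, and suppose that the roots of $F^q(z)-z$ lie in a subfield $L$ with $v(L^\times)=\ZZ$. If a fixed point of $F$ has multiplier $\lambda$ with $0<v(\lambda-\zeta)<\infty$, then $v(\lambda-\zeta)\in q\ZZ$.
\end{Lemma}

\begin{proof}
Call the fixed point $w$, and let $D=w+\rho\OO$ be the essential disc containing it. The polynomial $\overline{F}_D(z)-z$ has degree at least $2$, and its root at $0$ is simple because $\overline{\lambda}=\overline{\zeta}\neq 1$. So it has a non-zero root. By Lemma~\ref{lem:discs}~(\ref{it:count}), $F$ has a fixed point $w'$ with $v(w'-w)=v(\rho)$.

Both $w$ and $w'$ lie in $L$, so we may take $\rho=w'-w\in L$. The fixed points of $F_D^q$ then lie in $L$, and Lemma~\ref{lem:congruence} applies to $g=F_D$.
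\end{proof}

\section{The proof of Theorem~\ref{th:main}}\label{sec:global}

Let $K$ be a number field. We normalize each finite place so that $v(K^\times)=\ZZ$, and use Section~\ref{sec:local} with $\Omega=\CC_v$. Theorems~\ref{th:main}, \ref{th:fixed}, and~\ref{th:quad} only become stronger when $K$ is enlarged, so we may adjoin roots of unity as needed.

Let $\mu_n$ be the group of $n$th roots of unity, write $q_\zeta$ for the order of $\zeta\in\mu_n$, and set
\[Z_4=\{-1,i,-i\},\qquad Z_n=\mu_n\setminus\{1,-1\}\quad\text{for }n\geq 5.\]
Suppose that $\mu_n\subseteq K$, and that $S$ is a finite set of places containing the archimedean ones and those dividing $n$. Define $\Lambda_n(K,S)$ to be the set of $\lambda\in K\setminus Z_n$ such that
\[\max\{0,v(\lambda-\zeta)\}\in q_\zeta\ZZ\qquad\text{for all }\zeta\in Z_n\text{ and all }v\notin S.\]
Lemma~\ref{lem:polycong}, applied with $L=K$ at each $v\notin S$, says the following.

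\begin{Lemma}\label{lem:inLambda}
If $F\in K[z]$ splits at level $n\geq 4$ over $K$, then the multiplier of every fixed point of $F$ lies in $Z_n\cup\Lambda_n(K,S)$.\qed
\end{Lemma}

The next step is the method of Darmon and Granville~\cite{dg}, which was applied to one-parameter families of polynomials in~\cite{ingram}. In our case the covering curve can be written down.

\begin{Lemma}\label{lem:curve}
For $n\geq 4$ there are a smooth, projective, geometrically irreducible curve $X_n/K$, a Galois cover $\pi:X_n\to\PP^1$ branched exactly over $Z_n$, and a finite extension $K'/K$, such that
\[\Lambda_n(K,S)\subseteq\pi(X_n(K')).\]
The genus of $X_n$ is $1$ if $n=4$, and at least $2$ if $n\geq 5$. In particular, $\Lambda_n(K,S)$ is finite for $n\geq 5$.
\end{Lemma}

\begin{proof}
Fix $\zeta_0\in Z_n$ of order $n$. Let $X_n$ be the curve whose function field is obtained from $K(x)$ by adjoining elements $t_\zeta$ with
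\begin{equation}\label{eq:kummer}
t_\zeta^{q_\zeta}=\frac{x-\zeta}{x-\zeta_0},\qquad\zeta\in Z_n\setminus\{\zeta_0\},
\end{equation}
and let $\pi=x$. The extension generated by $t_\zeta$ is totally ramified over $\zeta$, where the others are unramified. So $X_n$ is geometrically irreducible, and $\pi$ is abelian with ramification index $q_\zeta$ over each $\zeta\neq\zeta_0$ in $Z_n$. Over $\zeta_0$ the index is the least common multiple of these $q_\zeta$, which is $n$ because $\zeta_0^{-1}\in Z_n\setminus\{\zeta_0\}$. There is no other ramification, and hence the genus $\gamma$ satisfies
\[2\gamma-2=\deg(\pi)\Biggl(-2+\sum_{\zeta\in Z_n}\left(1-\frac{1}{q_\zeta}\right)\Biggr).\]
For $n=4$ the sum is $\frac12+\frac34+\frac34=2$. For $n\geq 5$ it has at least four terms, each at least $\frac23$. This gives the claims about the genus.

Enlarging $S$ only enlarges $\Lambda_n(K,S)$, so we may assume that the ring of $S$-integers is a principal ideal domain. The group of $S$-units is finitely generated, and so there is a finite extension $K'/K$ in which every $S$-unit is an $n$th power.

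Write $\lambda\in\Lambda_n(K,S)$ as $a/b$, with $a$ and $b$ coprime $S$-integers. For $v\notin S$ and $\zeta\in Z_n$ we have
\[v(a-\zeta b)=\max\{0,v(\lambda-\zeta)\}\in q_\zeta\ZZ.\]
So $a-\zeta b$ is an $S$-unit times a $q_\zeta$th power, and is therefore a $q_\zeta$th power in $K'$. Since $q_\zeta$ divides $q_{\zeta_0}=n$, the equations~\eqref{eq:kummer} with $x=\lambda$ have a solution in $K'$. They define an \'etale cover of $\AA^1\setminus Z_n$, so this solution is a point of $X_n(K')$. Finally, a curve of genus at least $2$ has finitely many points over a number field~\cite{faltings1}.
\end{proof}

The finite set just constructed does not depend on the degree. We will apply it to an iterate $F=f^k$, and use a single auxiliary prime to bound both $k$ and $\deg f$.

\begin{Lemma}\label{lem:degree}
Let $\Sigma\subseteq K$ be finite, and let $m\geq 2$. There is a prime $p$, depending only on $K$, $\Sigma$, and $m$, with the following property. Suppose that $f\in K[z]$ has degree $d\geq 2$ and splits at level $km$, and that every fixed point of $f^k$ has multiplier in $\Sigma$. Then
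\[d^{k-1}<2k(p+1).\]
\end{Lemma}

\begin{proof}
Infinitely many places of $K$ have prime residue field. Choose one, $v$, with residue field $\FF_p$, such that each $\sigma\in\Sigma$ is $v$-integral and each of $\sigma-1$ and $\sigma^m-1$ is either zero or a $v$-unit. Set $F=f^k$. We will count the $d^k$ roots of $F(z)-z$.

To count the multiple roots, embed $K$ in $\CC$ and use the theory of Leau and Fatou~\cite[\S10]{milnorbook}. A fixed point of $F$ of multiplicity $r\geq 2$ has $r-1$ immediate basins. These are distinct Fatou components fixed by $F$, and each contains a critical point of $F$. Each therefore belongs to a cycle of at most $k$ components under $f$, one of which contains a critical point of $f$. There are consequently at most $k(d-1)$ such basins. As $r\leq 2(r-1)$, the multiple roots have total multiplicity at most $2k(d-1)$. The same theory shows that $f$ has at most $d-1$ cycles whose multiplier is a root of unity.

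We count the simple roots in $\CC_v$. By Lemma~\ref{lem:discs}~(\ref{it:exists}), each lies in an essential disc $D$ for $F$. Its multiplier $\sigma$ is not $1$, so $\overline{\sigma}\neq 1$, and it reduces to a simple root of $\overline{F}_D(z)-z$. By Lemma~\ref{lem:discs}~(\ref{it:few}), each essential disc contains at most $p$ simple roots. It remains to show that there are at most $2k(d-1)$ essential discs.

At most $k(d-1)$ of them contain a fixed point of $F$ whose multiplier is a root of unity. Let $D$ be one of the others, and put $e=\deg_DF$. Every fixed point of $\overline{F}_D$ then has a multiplier $\overline{\sigma}$ with $\overline{\sigma}^m\neq 1$. So $\overline{F}_D(z)-z$ has $e$ distinct roots, and they are all simple as roots of $\overline{F}_D^{\,m}(z)-z$. The latter polynomial has degree $e^m>e$, and hence has at least $e+1$ distinct roots. By Lemma~\ref{lem:discs}~(\ref{it:few}) we obtain
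\[2\leq e=\prod_{j=0}^{k-1}\deg_{f^j(D)}f\leq p-1.\]
Some factor lies between $2$ and $p-1$, and by~\eqref{eq:crit} the corresponding disc $f^j(D)$ contains a critical point of $f$. Essential discs are disjoint and are permuted in cycles of length at most $k$, so there are at most $k(d-1)$ discs of this second kind.

Altogether, $d^k\leq 2k(d-1)+2k(d-1)p<2k(p+1)d$.
\end{proof}

Lastly, we recover $f$ from its multipliers. The case $k=2$ of the next lemma is due to Huguin~\cite{huguin}. Our proof adapts to general $k$ the count of critical points described there and in~\cite{favre}.

\begin{Lemma}\label{lem:recover}
Let $d,k\geq 2$, and let $\Sigma\subseteq\overline{\QQ}$ be finite. There are only finitely many conjugacy classes of $f\in\overline{\QQ}[z]$ of degree $d$ such that every fixed point of $f^k$ has multiplier in $\Sigma$.
\end{Lemma}

\begin{proof}
Every class contains a polynomial $z^d+b_{d-2}z^{d-2}+\cdots+b_0$. The symmetric functions of the multipliers of the fixed points of $f^k$ are polynomials in the $b_i$, so our condition defines a Zariski closed subset of $\AA^{d-1}$. If this set is infinite, it contains an irreducible curve $C$. Choose a place $v$ of $\overline{\QQ}(C)$, trivial on $\overline{\QQ}$, at which some $b_i$ has a pole. We obtain a field $\Omega$ of residue characteristic $0$, and a polynomial $f\in\Omega[z]\setminus\OO[z]$ of the above form, such that every fixed point of $F=f^k$ has multiplier in $\OO$.

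All $d^k$ fixed points of $F$ lie in essential discs for $F$. Consider a cycle of these discs under $f$, of length $\ell$, on which $f$ has degrees $\delta_1,\dots,\delta_\ell$. By~\eqref{eq:crit} the cycle contains $c=\sum(\delta_j-1)\geq 1$ critical points of $f$. It contains $\ell(\delta_1\cdots\delta_\ell)^{k/\ell}$ fixed points of $F$, and we claim that
\begin{equation}\label{eq:cycle}
\ell(\delta_1\cdots\delta_\ell)^{k/\ell}\leq(1+c)^k.
\end{equation}
If $\ell=1$ this is an equality. If $c=1$, the left side is $\ell\, 2^{k/\ell}\leq 2^{\ell-1+k/\ell}\leq 2^k$. If $\ell,c\geq 2$, then the inequality of arithmetic and geometric means bounds the left side by
\[\ell\left(1+\frac{c}{\ell}\right)^k\leq k\left(1+\frac c2\right)^k\leq k\left(\frac23\right)^k(1+c)^k\leq(1+c)^k.\]

Next, for $c,c'\geq 1$ we have
\begin{equation}\label{eq:super}
(1+c)^k+(1+c')^k<(1+c+c')^k.
\end{equation}
For $k=2$ the difference is $2cc'-1>0$, and the case $k>2$ follows on dividing by the right side. If there were $r\geq 2$ cycles of essential discs, containing $c_1,\dots,c_r$ critical points, then~\eqref{eq:cycle} and~\eqref{eq:super} would give
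\[d^k\leq\sum_{i=1}^r(1+c_i)^k<(1+c_1+\cdots+c_r)^k\leq d^k.\]
So there is only one cycle. It contains a fixed point of $f$, and therefore consists of a single disc $D=a+\rho\OO$, with $f(D)=D$ and $\deg_Df=d$.

The leading coefficient of $f_D$ is $\rho^{d-1}$, so $\rho$ is a unit. By~\eqref{eq:crit}, $D$ contains all of the critical points of $f$. Since $\kappa$ has characteristic $0$, it also contains their mean, which is $0$. Thus $D=\OO$ and $f\in\OO[z]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $m\geq 5$, assume that $\mu_m\subseteq K$, and let $S$ consist of the archimedean places and those dividing $m$. The set $\Sigma=Z_m\cup\Lambda_m(K,S)$ is finite by Lemma~\ref{lem:curve}. Let $p$ be the prime attached to it by Lemma~\ref{lem:degree}.

Suppose that $f$ has degree $d\geq 2$ and splits at level $km$, where $k\geq 2$. Then $f^k$ splits at level $m$, so by Lemma~\ref{lem:inLambda} all of its fixed points have multiplier in $\Sigma$. Hence
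\begin{equation}\label{eq:dk}
d^{k-1}<2k(p+1).
\end{equation}
For a given $k\geq 2$ this bounds $d$, and for each $d$ Lemma~\ref{lem:recover} leaves finitely many conjugacy classes.

Every composite $n\geq 10$ can be written as $km$ with $k\geq 2$ and $m\geq 5$, by taking $k$ to be its least prime factor. This proves the first claim. For the second, take $m=5$ and $N=5k$, where $k\geq 2$ is so large that $2^{k-1}\geq 2k(p+1)$. Then~\eqref{eq:dk} fails for every $d\geq 2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shaf}]
The splitting fields in question have degree at most $(d^n)!$ over $K$ and are unramified outside $S$. By the Hermite--Minkowski theorem, they all lie in a single number field. Apply Theorem~\ref{th:main} over that field.
\end{proof}

\section{Prime levels and small levels}\label{sec:small}

When $n$ is prime we cannot pass to an iterate, and must work with the fixed points of $f$ itself. For $d\leq 3$ their multipliers determine the conjugacy class. For $d\geq 4$, Sugiyama~\cite[Main Theorem~1]{sugiyama} showed that at most $(d-2)!$ classes share a given collection of fixed-point multipliers, provided that none of the multipliers is $1$. So for every $d\geq 2$, the multiplier map
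\begin{equation}\label{eq:multmap}
\polym{d}\setminus\per{1}{1}\longrightarrow\operatorname{Sym}^d\AA^1
\end{equation}
has finite fibres.

\begin{proof}[Proof of Theorem~\ref{th:fixed}]
For $n\geq 5$, the result follows from Lemmas~\ref{lem:inLambda} and~\ref{lem:curve} and the finiteness of the fibres of~\eqref{eq:multmap}.

Let $n=4$, and take $\pi:X_4\to\PP^1$ and $K'$ from Lemma~\ref{lem:curve}. Enlarging $K'$ if necessary, we regard $E=X_4$ as an elliptic curve. The function $\psi=1/(1-\pi)$ is a Galois cover of $\PP^1$, branched exactly over $\frac12$ and $\frac{1\pm i}{2}$. Let $U\subseteq E$ be the complement of its poles, and let $V\subseteq E^d$ be the closure of the hypersurface
\[\left\{(P_1,\dots,P_d)\in U^d:\psi(P_1)+\cdots+\psi(P_d)=0\right\}.\]

Suppose that the polynomials which split at level $4$ are Zariski dense in $\polym{d}$. They remain dense after we discard those with a fixed-point multiplier in $\mu_4$. The multipliers of each remaining polynomial satisfy $\sum_{j=1}^d 1/(1-\lambda_j)=0$, by the residue theorem for $dz/(z-f(z))$. By Lemmas~\ref{lem:inLambda} and~\ref{lem:curve}, they therefore lift to a point of $V(K')$. Since~\eqref{eq:multmap} has finite fibres, the Zariski closure of $V(K')$ has dimension $d-1$.

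By Faltings' theorem on subvarieties of abelian varieties~\cite{faltings2}, $V(K')$ is covered by finitely many translates of abelian subvarieties of $E^d$, each contained in $V$. One of these translates, $T$, has dimension $d-1$, and so is a component of $V$. The map $U^d\to\AA^d$ induced by $\psi$ is finite, and hence it sends $T\cap U^d$ onto the hyperplane $u_1+\cdots+u_d=0$.

Let $\omega\neq 0$ be an invariant differential on $E$, let $\omega_j$ be its pull-back from the $j$th factor, and write $d\psi=\psi'\omega$. There is a constant vector $\alpha\neq 0$ such that the tangent space of $T$ at every point is the kernel of $\sum\alpha_j\omega_j$. Since $\sum\psi(P_j)$ vanishes on $T\cap U^d$, the vector
\[(\psi'(P_1),\dots,\psi'(P_d))\]
is a multiple of $\alpha$ at every point of $T\cap U^d$. At a point over $(0,\dots,0)$, none of its entries vanishes, and so no entry of $\alpha$ vanishes. At a point over $(\frac12,-\frac12,0,\dots,0)$, the first entry vanishes and the second does not. This is a contradiction.
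\end{proof}

Over $\QQ$, the congruences at level $8$ amount to a classical Diophantine equation, and the prime $3$ excludes its trivial solutions.

\begin{proof}[Proof of Theorem~\ref{th:Q}]
Suppose that $f$ splits at level $8$ over $\QQ$. Write the multiplier of a fixed point as $\lambda=a/b$, with $a$ and $b$ coprime integers.

If an odd prime $p$ divides $a^4+b^4$, then $p\nmid b$, and $\lambda$ is congruent to exactly one primitive eighth root of unity $\zeta\in\CC_p$. By Lemma~\ref{lem:polycong},
\[v_p(a^4+b^4)=v_p(\lambda-\zeta)\in 8\ZZ.\]
It follows that $a^4+b^4$ is $y^2$ or $2y^2$ for some integer $y$. Fermat showed that the equations $X^4\pm Y^4=Z^2$ have no solutions in non-zero integers~\cite[Chapter~4]{mordell}. In the first case, then, $a=0$. In the second, $a$ and $b$ are odd and
\[y^4-(ab)^4=\left(\frac{a^4-b^4}{2}\right)^2,\]
so that $a^4=b^4$. Thus $\lambda\in\{0,1,-1\}$.

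In particular $\lambda$ is $3$-adically integral, and so $f$ has an essential disc $D\subseteq\CC_3$. Put $g=\overline{f}_D$ and $e=\deg g\geq 2$. By Lemma~\ref{lem:discs}~(\ref{it:few}), $g^8(z)-z$ has at most three distinct roots. They are permuted by $g$ in cycles of length dividing $8$, so each root $x$ is fixed by $g^2$. By Lemma~\ref{lem:discs}~(\ref{it:count}), $(g^2)'(x)$ is the reduction of the multiplier of a fixed point of $f^2$. That multiplier is rational, so $(g^2)'(x)\in\FF_3$ and $(g^4)'(x)\in\{0,1\}$.

If $(g^4)'(x)=0$, then $x$ is a simple root of both $g^4(z)-z$ and $g^8(z)-z$. Otherwise $g^4(z)=z+c(z-x)^r+\cdots$ with $c\neq 0$ and $r\geq 2$, and then $g^8(z)=z+2c(z-x)^r+\cdots$. In either case $x$ has the same multiplicity in the two polynomials. Summing over $x$ gives $e^8=e^4$, which is impossible.
\end{proof}

\section{Quadratic rational functions}\label{sec:quad}

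Let $f$ be a rational function of degree $2$. Let $\lambda_1,\lambda_2,\lambda_3$ be the multipliers of its fixed points, and $\sigma_1,\sigma_2,\sigma_3$ their elementary symmetric functions. Milnor~\cite[\S3]{milnor} showed that the $\lambda_j$ determine the conjugacy class of $f$, that $\sigma_3=\sigma_1-2$, and that a cycle of period $2$ has multiplier
\begin{equation}\label{eq:tau}
\tau=2\sigma_1+\sigma_2=1+(1+\lambda_1)(1+\lambda_2)(1+\lambda_3).
\end{equation}
We take~\eqref{eq:tau} as the definition of $\tau=\tau(f)$. If $\tau\neq 1$, then no $\lambda_j$ is $-1$. The fixed points of $f$ then account for only three of the five fixed points of $f^2$, and so a cycle of period $2$ exists.

Fix $n=2m$ with $m\geq 5$, assume that $\mu_n\subseteq K$, and let $S$ be a finite set of places containing the archimedean ones and those dividing $n$. Lemma~\ref{lem:congruence} need not apply at a fixed point of $f$, but it does apply to the $2$-cycle.

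\begin{Lemma}\label{lem:twocycle}
If $f\in K(z)$ has degree $2$ and splits at level $n$, then $\tau$ lies in the finite set $\{0,1\}\cup Z_m\cup\Lambda_m(K,S)$.
\end{Lemma}

\begin{proof}
Suppose that $\tau\notin\{0,1\}\cup Z_m$. The $2$-cycle is $K$-rational and contains no critical point. By a change of coordinates over $K$ we move it to $\{0,\infty\}$, and move the other pole of $f$ to $-1$. Then $f=t/h$, where
\[h(z)=\frac{z(1+z)}{1+\nu z}\]
and $t,\nu\in K^\times$. A direct calculation gives
\[f^2=t\,\varphi(h/t)=h\cdot\frac{\nu+h/t}{1+h/t},\qquad\text{where }\varphi(u)=\frac{u(\nu+u)}{1+u}.\]
Differentiating at $0$ shows that $\nu=\tau$.

Let $v\notin S$ and $\zeta\in Z_m$ satisfy $v(\tau-\zeta)>0$. Then $\overline{\tau}\neq 0,1$, so $h$ and $\varphi$ lie in $R$ and have reductions of degree $2$. If $v(t)\leq 0$, set $g=f^2$. This lies in $R$, and $\overline{g}$ is a non-constant rational function of $\overline{h}$, so $\deg\overline{g}\geq 2$. If $v(t)>0$, set
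\[g(z)=t^{-1}f^2(tz)=\varphi\left(\frac{z(1+tz)}{1+\tau tz}\right).\]
This also lies in $R$, and $\overline{g}=\overline{\varphi}$.

In both cases $g(0)=0$, $g'(0)=\tau$, and $g$ is conjugate to $f^2$ over $K$. So the fixed points of $g^{q_\zeta}$ are $K$-rational, and Lemma~\ref{lem:congruence} gives $v(\tau-\zeta)\in q_\zeta\ZZ$. Thus $\tau\in\Lambda_m(K,S)$, which is finite by Lemma~\ref{lem:curve}.
\end{proof}

Once $\tau$ is under control, $f$ cannot degenerate at the places we need for the fixed points.

\begin{Lemma}\label{lem:quadfixed}
Suppose that $f\in K(z)$ has degree $2$ and splits at level $n$, and that $\tau$ is an $S$-integer. Then every fixed point of $f$ has multiplier in $\{0\}\cup Z_n\cup\Lambda_n(K,S)$.
\end{Lemma}

\begin{proof}
Consider a fixed point with multiplier $\lambda\notin\{0\}\cup Z_n$, and let $v\notin S$ and $\zeta\in Z_n$ satisfy $v(\lambda-\zeta)>0$. Then $\lambda$, $1-\lambda$, and $1+\lambda$ are $v$-units.

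Over $K$, move the fixed point to $0$ and its other preimage to $\infty$. After multiplying the coordinate by a suitable $\rho\in\CC_v^\times$, the map becomes
\[g(z)=\frac{\lambda z}{1+\beta z+z^2}.\]
The other fixed points are the roots $z_1,z_2$ of $z^2+\beta z+1-\lambda$, and their multipliers are $(1-z_j^2)/\lambda$. Substituting in~\eqref{eq:tau},
\[\tau-1=\frac{(1+\lambda)\left(4-(1+\lambda)\beta^2\right)}{\lambda^2}.\]
Hence $\beta\in\OO$. It follows that $g\in R$, that $\deg\overline{g}=2$, and that $z_1$ and $z_2$ are units.

The non-zero finite fixed points of $g^n$ lie in $\rho K^\times$. One of them, $z_1$, is a unit, so all of them have valuation in $\ZZ$. Lemma~\ref{lem:congruence} now gives $v(\lambda-\zeta)\in q_\zeta\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quad}]
By Lemma~\ref{lem:twocycle}, $\tau$ takes finitely many values on the maps that split at level $n$. Enlarge $S$ so that these values are $S$-integers. By Lemmas~\ref{lem:quadfixed} and~\ref{lem:curve}, the fixed-point multipliers then lie in a finite set, and so there are finitely many conjugacy classes.

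For the second claim, note that the count of parabolic basins in Lemma~\ref{lem:degree} applies to a quadratic rational function $f$, with two critical points in place of $d-1$. So $f^j$ has at least $2^j+1-4j$ distinct fixed points. In particular $f$ has infinitely many periodic points, and $f^{10}$ has at least three fixed points.

Choose maps $f_1,\dots,f_r$ that split at level $10$ over $K$, one from each conjugacy class containing such a map. By Northcott's theorem, each has only finitely many periodic points in $\PP^1(K)$. So there is a multiple $N$ of $10$ at which no $f_i$ splits. If $f$ splits at level $N$, then it is conjugate to some $f_i$, by a M\"obius transformation that carries the fixed points of $f^{10}$ to those of $f_i^{10}$. This transformation sends three $K$-rational points to $K$-rational points, and so is defined over $K$. Then $f_i$ splits at level $N$ as well, a contradiction.
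\end{proof}

\begin{thebibliography}{99}

\bibitem{benedetto} R.~L.~Benedetto, Preperiodic points of polynomials over global fields, \emph{J. Reine Angew. Math.} \textbf{608} (2007), 123--153.

\bibitem{bce} J.~Blanc, J.~K.~Canci, and N.~D.~Elkies, Moduli spaces of quadratic rational maps with a marked periodic point of small order, \emph{Int. Math. Res. Not.} (2015), no.~23, 12459--12489.

\bibitem{dg} H.~Darmon and A.~Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, \emph{Bull. London Math. Soc.} \textbf{27} (1995), 513--543.

\bibitem{dp} J.~R.~Doyle and B.~Poonen, Gonality of dynatomic curves and strong uniform boundedness of preperiodic points, \emph{Compos. Math.} \textbf{156} (2020), 733--743.

\bibitem{ds} J.~R.~Doyle and J.~H.~Silverman, Moduli spaces for dynamical systems with portraits, \emph{Illinois J. Math.} \textbf{64} (2020), 375--465.

\bibitem{faltings1} G.~Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} \textbf{73} (1983), 349--366.

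\bibitem{faltings2} G.~Faltings, The general case of S.~Lang's conjecture, in \emph{Barsotti Symposium in Algebraic Geometry}, Academic Press, 1994, 175--182.

\bibitem{favre} C.~Favre, Blow-up of multipliers of periodic orbits in one dimensional dynamics, preprint, 2024.

\bibitem{fps} E.~V.~Flynn, B.~Poonen, and E.~F.~Schaefer, Cycles of quadratic polynomials and rational points on a genus-2 curve, \emph{Duke Math. J.} \textbf{90} (1997), 435--463.

\bibitem{huguin} V.~Huguin, Moduli spaces of polynomial maps and multipliers at small cycles, arXiv:2412.19335.

\bibitem{ingram} P.~Ingram, Canonical heights and preperiodic points for weighted homogeneous families of polynomials, arXiv:1510.08807.

\bibitem{jx} Z.~Ji and J.~Xie, Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation, arXiv:2607.12561.

\bibitem{krumm} D.~Krumm, A finiteness theorem for specializations of dynatomic polynomials, \emph{Algebra Number Theory} \textbf{13} (2019), 963--993.

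\bibitem{lrl} K.-O.~Lindahl and J.~Rivera-Letelier, Optimal cycles in ultrametric dynamics and minimally ramified power series, \emph{Compos. Math.} \textbf{152} (2016), 187--222.

\bibitem{looper} N.~R.~Looper, The uniform boundedness and dynamical Lang conjectures for polynomials, arXiv:2105.05240.

\bibitem{milnor} J.~Milnor, Geometry and dynamics of quadratic rational maps, \emph{Experiment. Math.} \textbf{2} (1993), 37--83.

\bibitem{milnorbook} J.~Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton University Press, 2006.

\bibitem{mordell} L.~J.~Mordell, \emph{Diophantine Equations}, Academic Press, 1969.

\bibitem{morton} P.~Morton, Arithmetic properties of periodic points of quadratic maps, II, \emph{Acta Arith.} \textbf{87} (1998), 89--102.

\bibitem{ms1} P.~Morton and J.~H.~Silverman, Rational periodic points of rational functions, \emph{Internat. Math. Res. Notices} (1994), no.~2, 97--110.

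\bibitem{ms2} P.~Morton and J.~H.~Silverman, Periodic points, multiplicities, and dynamical units, \emph{J. Reine Angew. Math.} \textbf{461} (1995), 81--122.

\bibitem{sugiyama} T.~Sugiyama, The moduli space of polynomial maps and their fixed-point multipliers, \emph{Adv. Math.} \textbf{322} (2017), 132--185.

\bibitem{zhang} R.~Zhang, Dynamical uniform boundedness for unicritical polynomials, arXiv:2609.13431.

\end{thebibliography}

\end{document}
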